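\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zhat}{\widehat{\mathbb{Z}}}
\newcommand{\Phat}{\widehat{P}}
\newcommand{\Fhat}{\widehat{F}}
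\newcommand{\GT}{\widehat{\mathrm{GT}}}
\newcommand{\GQ}{\mathrm{Gal}(\overline{\mathbb{Q}}/\mathbb{Q})}
\newcommand{\YD}{\mathrm{YD}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ot}{\otimes}
\newcommand{\bb}[1]{[\![#1]\!]}

\title{The Properad of Hopf Algebras\\ and the Grothendieck--Teichm\"uller Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Preface}

Hopf algebras were among the first structures to be described by a prop \cite{maclane}. They have remained a test case for every formalism of operations with several inputs and outputs. Vallette isolated the connected compositions in the notion of a properad \cite{vallette}, and Merkulov and Vallette built the corresponding deformation theory \cite{mv}. Hackney, Robertson, and Yau \cite{hry} began the homotopy theory of properads, with deformation theory as one of their goals. Their foundations have since been developed by Chu and Hackney \cite{ch} and by Barkan and Steinebrunner \cite{bs}.

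For operads, a central achievement of this kind of theory is a computation of symmetries. Drinfeld \cite{drinfeld} defined the Grothendieck--Teichm\"uller group $\GT$ as the group of universal ways to change the associator and the braiding of a braided category. It contains $\GQ$ \cite{drinfeld,ihara}. Fresse \cite{fresse} and Horel \cite{horel} identified its rational and profinite forms with the homotopy automorphism groups of the completed little discs operad. For extensions to surfaces, see \cite{bhr,br,lns}.

For properads of bialgebras, the corresponding theorems are in characteristic zero. Etingof and Kazhdan \cite{ek} used Drinfeld's constructions to quantize Lie bialgebras and to invert the quantization. Merkulov and Willwacher \cite{mw} showed that the homotopy automorphisms of the completed properad of Lie bialgebras are essentially given by the pro-unipotent Grothendieck--Teichm\"uller group. \v{S}evera \cite{severa} and Pulmann and \v{S}evera \cite{ps} explained the role of braids: a Hopf algebra has a nerve, which is a braided object satisfying a Segal condition. This paper treats the profinite case, in which the whole absolute Galois group is visible.

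\section{Introduction}

\begin{abstract}
The properad of Hopf algebras in sets is completed with respect to the finite Hopf algebras generated from cocommutative ones by nilpotent extensions. The outer automorphism group of this completion is shown to be the profinite Grothendieck--Teichm\"uller group $\GT$, and its center is $\Zhat$, generated by the square of the antipode. For the full profinite completion, every outer automorphism is shown to come from a unique element of $\GT$. No compatibility with braids is assumed. The main tool is a characterization of profinite pure braids as the natural endomorphisms of a tensor product of Yetter--Drinfeld modules.
\end{abstract}

\subsection*{The Properad of Hopf Algebras}

All Hopf algebras in this paper have an invertible antipode. A \emph{word} with $m$ inputs and $n$ outputs is a composite of products, coproducts, units, counits, antipodes and their inverses, and permutations, taken modulo the Hopf algebra axioms. No linear combinations are allowed. Words form a properad $\sH$ in sets.

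A Hopf algebra is \emph{finite} if it lives in a symmetric monoidal category with finite hom sets. Finite groups and finite-dimensional Hopf algebras over finite fields are examples. Completing $\sH$ with respect to all finite Hopf algebras gives its profinite completion $\widehat{\sH}$. An automorphism of $\widehat{\sH}$ is a reversible universal rule that puts a new Hopf structure on the underlying object of each finite Hopf algebra. The obvious non-inner example is reversal of the coproduct.

The results recalled above fit into the following table.
\begin{center}
\begin{tabular}{|c|c|c|}\hline
& characteristic zero & profinite\\ \hline
little discs (an operad) & \cite{fresse} & \cite{horel}\\
bialgebras (a properad) & \cite{ek,mw} & ?\\ \hline
\end{tabular}
\end{center}
The empty entry is our subject.
\begin{quotation}
What are the automorphisms of the properad of Hopf algebras after profinite completion?
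\end{quotation}

\subsection*{Automorphisms of the Completed Properad}

In the theory of quantization, one completes along the cocommutative Hopf algebras. The profinite counterpart is as follows. A \emph{nilpotent extension} of $L$ is a truncated graded Hopf algebra whose part of degree zero is $L$. A class $\cV$ of finite Hopf algebras is an \emph{admissible variety} if it is defined by equations between profinite words, contains the cocommutative ones, and is closed under nilpotent extensions. It determines a completion $\sH_\cV$.

The largest admissible variety gives $\widehat{\sH}$. The smallest is denoted by $\cN$, and its members are called \emph{nearly cocommutative}. It includes the truncations of all connected graded Hopf algebras of finite type over finite fields.

\begin{maintheorem}\label{thmA}
There is an isomorphism
\[
\GT\ \cong\ \Out(\sH_\cN).
\]
The center of $\sH_\cN$ is $\{S^{2m}: m\in\Zhat\}\cong\Zhat$, where $S$ is the antipode. An element $(\lambda,f)\in\GT$ sends $S$ to $S^\lambda$.
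\end{maintheorem}

So $\GT$ can be defined from the Hopf algebra axioms, with no mention of braids or curves. In particular $\GQ$ embeds in $\Out(\sH_\cN)$, and it acts on the center through the cyclotomic character.

The isomorphism sends $g$ to a \emph{twisting} operation $L\mapsto L^g$, which is defined whenever the $g$-twisted nerve of $L$ satisfies the Segal condition. Let $\GT_\cV\subseteq\GT$ consist of the elements $g$ such that twisting by $g$ and by $g^{-1}$ is defined on $\cV$ and preserves $\cV$.

\begin{maintheorem}\label{thmB}
For every admissible variety $\cV$, the subset $\GT_\cV$ is a subgroup, and twisting gives an isomorphism $\GT_\cV\cong\Out(\sH_\cV)$. The center of $\sH_\cV$ is $\{S^{2m}\}\cong\Zhat$. In particular, every outer automorphism of the full profinite completion $\widehat{\sH}$ is twisting by a unique element of $\GT$.
\end{maintheorem}

We do not decide whether every element of $\GT$ acts on $\widehat{\sH}$. Section \ref{sec:next} reduces this to the invertibility of an explicit operation.

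Two difficulties separate these theorems from their analogs in characteristic zero. First, an element of $\GT$ is not a formal deformation of the identity, so there is no perturbative reason for the twisted Segal maps to be invertible. A similar problem occurs for profinite tangles \cite{furusho,rs}. Second, there is no deformation complex with which to classify automorphisms. We use instead a characterization of profinite braids (Theorem \ref{thm:braids}), in the spirit of Artin's characterization of braids among the automorphisms of a free group.

\subsection*{Section Summaries}

Section \ref{sec:finite} sets up completions and Yetter--Drinfeld modules. In section \ref{sec:braids} we compute the natural endomorphisms of a tensor product of such modules. In section \ref{sec:twists} we recall $\GT$ and show that a linear change of associator and braiding is equivalent to a group-like one. In section \ref{sec:segal} we twist Hopf algebras and prove that $\GT_\cN=\GT$. Section \ref{sec:auto} contains the proof of Theorem \ref{thmB}, and hence of Theorem \ref{thmA}.

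\section{Finite Hopf Algebras}\label{sec:finite}

This section defines the completions of $\sH$ and collects the constructions used later.

\begin{convention}
Categories are essentially small. Monoidal categories are strict unless they have been twisted. Formulas with elements, including Sweedler notation, abbreviate composites of morphisms. We often omit $\ot$ between objects.

A category is \textbf{hom-finite} if its hom sets are finite. We will often use that, in such a category, an endomorphism which is monic or epic is invertible.
\end{convention}

\subsection{Completions}

Let $\sH(m;n)$ be the set of maps $L^{\ot m}\to L^{\ot n}$ in the free symmetric monoidal category on a Hopf algebra $L$. These sets form a prop, and therefore a properad. Let $\widehat{\sH}$ be the inverse limit of the hom-finite quotients of this prop. Its elements are called \textbf{profinite words}.

A profinite word can be evaluated on every finite Hopf algebra. On any finite list of them, it agrees with one ordinary word. So profinite words commute with Hopf maps and with symmetric monoidal functors, and they act factorwise on tensor products of Hopf algebras. Since $\eta\colon\one\to L$ is a Hopf map, the only profinite word with no inputs and $n$ outputs is $\eta^{\ot n}$.

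\begin{definition}
\begin{enumerate}
\item A \textbf{variety} $\cV$ is the class of all finite Hopf algebras that satisfy a given set of equations between profinite words. The quotient of $\widehat{\sH}$ by all equations valid in $\cV$ is denoted by $\sH_\cV$.
\item Suppose $\cC$ is a hom-finite additive symmetric monoidal category. Let $\cC^{\le N}$ be the category of graded objects $(X_0,\dots,X_N)$, with the graded tensor product truncated above degree $N$. A Hopf algebra $K$ in $\cC^{\le N}$ is a \textbf{nilpotent extension} of $K_0$. It is of \textbf{first order} if $N=1$.
\item A variety is \textbf{admissible} if it contains all cocommutative finite Hopf algebras and is closed under nilpotent extensions. The intersection of all admissible varieties is $\cN$.
\end{enumerate}
\end{definition}

We write $\cC^{[n]}$ for the result of applying $(-)^{\le1}$ to $\cC$ a total of $n$ times. Its objects are graded by the subsets of $\{1,\dots,n\}$, and its tensor product is indexed by disjoint unions.

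\begin{example}\label{ex:graded}
Suppose $K$ is an $\mathbb{N}$-graded Hopf algebra of finite type over a finite field, with $K_0$ cocommutative. Then all its truncations lie in $\cN$. This applies to connected Hopf algebras, and to bosonizations of finitely generated Nichols algebras over finite groups.
\end{example}

\begin{definition}
An \textbf{automorphism} of $\sH_\cV$ is a properad automorphism that is continuous in each arity. It is \textbf{inner} if it is conjugation by an invertible element of $\sH_\cV(1;1)$. The group of automorphisms modulo inner ones is $\Out(\sH_\cV)$. The \textbf{center} is the group of invertible elements that act trivially by conjugation.
\end{definition}

\begin{lemma}
Every automorphism of $\sH_\cV$ is an automorphism of props.
\end{lemma}

\begin{proof}
Composition along $n\ge1$ legs is a properadic composition. So an automorphism preserves the monoid $\sH_\cV(2;2)$ and fixes its unit $\id\ot\id$. Suppose $x$ and $y$ each have a leg. Up to a permutation of legs, $x\ot y$ is obtained by grafting $x$ to the first strand of $\id\ot\id$ and $y$ to the second. This is a composition along a connected wheel-free graph. The only operation without legs is $\id_\one$, and composition along zero legs is a tensor product.
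\end{proof}

Thus an automorphism $\Phi$ turns each $L\in\cV$ into a Hopf algebra $\Phi L\in\cV$ on the same object, with product $\Phi(\mu)$, coproduct $\Phi(\Delta)$, and so on. This construction is invertible and leaves Hopf maps unchanged. It commutes with symmetric monoidal functors, and it satisfies $\Phi\one=\one$ and $\Phi(L\ot L')=\Phi L\ot\Phi L'$.

\subsection{Test Categories}

\begin{definition}
A \textbf{test category} is a hom-finite additive symmetric monoidal category with cokernels, in which $\ot$ preserves cokernels in each variable. A \textbf{test functor} is an additive symmetric monoidal functor that preserves cokernels.
\end{definition}

Every hom-finite preadditive symmetric monoidal category embeds fully in a universal test category, namely its category of finitely presented additive presheaves under Day convolution.

Fix a prime $p$, and put $k=\overline{\mathbb{F}}_p$. For a hom-finite symmetric monoidal category $\sP$, let $\cL(\sP)$ be the test category obtained in this way from the linearization $\Fp[\sP]$. In particular, every finite Hopf algebra can be placed in an $\Fp$-linear test category without changing its equations.

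\subsection{Yetter--Drinfeld Modules}

Let $\YD(L)$ be the category of left Yetter--Drinfeld modules over $L$. Its objects have an action and a coaction $v\mapsto v_{(-1)}\ot v_{(0)}$, such that the coaction of $h\cdot v$ is $h_1v_{(-1)}S(h_3)\ot h_2\cdot v_{(0)}$. It is braided by
\[
c(v\ot w)=v_{(-1)}\cdot w\ot v_{(0)}.
\]
We write $t=c^2$ for the double braiding. For $V\in\YD(L)$ and $V'\in\YD(L')$, the object $V\ot V'$ is a Yetter--Drinfeld module $V\boxtimes V'$ over $L\ot L'$.

A \textbf{morphism over} a Hopf map $f\colon L\to K$, from $V\in\YD(L)$ to $W\in\YD(K)$, is a map that intertwines the actions and the coactions through $f$. This makes the pairs $(L,V)$ into a category. In a test category there is a universal morphism $V\to f_!V=K\ot_LV$ over $f$. Two special cases are
\[
Q=\eta_!\one\qquad\text{and}\qquad F=\varepsilon_!\colon\YD(L)\to\cC .
\]
Here $Q$ is $L$ with the regular action and the coaction $h\mapsto h_1S(h_3)\ot h_2$. The coproduct of $L$ makes $Q$ a cocommutative coalgebra in $\YD(L)$. The functor $F$ takes coinvariants of the action. The projections $F_2\colon F(XY)\to F(X)F(Y)$ make it braided oplax monoidal.

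We use Radford's theorem \cite{radford} in the categorical form of \cite{bespalov}. It says that, when idempotents split, Hopf algebras $K$ equipped with a Hopf retract $L$ are equivalent to Hopf algebras $B$ in $\YD(L)$. The correspondence is $K=B\#L$. Writing $b\mapsto b^1\ot b^2$ for the coproduct of $B$, the structure of $K=B\ot L$ is determined by
\[
hb=(h_1\cdot b)h_2,\qquad \Delta(b)=b^1b^2_{(-1)}\ot b^2_{(0)}.
\]
In particular, \emph{the category of pairs $(L,V)$ is equivalent to the category of Hopf algebras in $\cC^{\le1}$}. We write $L[V]$ for the first order extension attached to $(L,V)$, and $V\langle1\rangle$ for $V$ placed in degree one.

Let $\iota\colon L\to K=B\#L$ be the inclusion. The module $M=\iota_!\one$ is identified with $B$ by the coalgebra map $q\colon K\to B$, where $q(bh)=\varepsilon(h)b$. So it exists even without cokernels. Its coaction sends $q(x)$ to $x_1S(x_3)\ot q(x_2)$.

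\begin{lemma}\label{lem:singular}
Suppose $\Gamma\to B$ is a map of coalgebras in $\YD(L)$, with $\Gamma$ cocommutative. Then $\Gamma\to M$ is a morphism over $\iota$.
\end{lemma}

\begin{proof}
The action of $L$ on $M$ is its action on $B$, so only the coaction needs checking. Below, the subscripts in parentheses refer to the coaction of $L$ on $B$. For $x=bh$ with $b$ from $\Gamma$, we have
\begin{align*}
q(x_1)_{(-1)}\,x_2\ot q(x_1)_{(0)}
&=b^1_{(-1)}b^2h\ot b^1_{(0)}
=(b^1_{(-2)}\cdot b^2)\,b^1_{(-1)}h\ot b^1_{(0)}\\
&=b^1b^2_{(-1)}h\ot b^2_{(0)}=x_1\ot q(x_2).
\end{align*}
The third equality is the cocommutativity of $\Gamma$. Since $\Gamma\ot L\to K$ is a coalgebra map, this identity applies to the first factor of $\Delta(x)$. It gives $x_1S(x_3)\ot q(x_2)=q(x)_{(-1)}\ot q(x)_{(0)}$.
\end{proof}

\subsection{Natural Operations}

Fix an admissible variety $\cV$. A \textbf{model} $(L;V_1,\dots,V_n)$ is a Hopf algebra $L\in\cV$ together with $n$ Yetter--Drinfeld modules in the same hom-finite category. Words in the structure maps form a colored prop. Let $\sY$ be the inverse limit of its quotients defined by models. For $n=0$ this is $\sH_\cV$. Elements of $\sY$ are again called profinite words, and they commute with morphisms of models.

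Suppose $w$ and $w'$ are tensor products of copies of $L,V_1,\dots,V_n$. A \textbf{natural operation} $w\to w'$ assigns an element of $\Hom(w,w')\ot_{\Fp}k$ to each model in an $\Fp$-linear test category, compatibly with test functors. For a profinite set $X=\lim X_i$, write $k\bb{X}=\lim k[X_i]$ for the space of measures on $X$.

\begin{lemma}\label{lem:measures}
The space of natural operations $w\to w'$ is $k\bb{\sY(w,w')}$.
\end{lemma}

\begin{proof}
Suppose a model defines the quotient $\sP$. Then it is the image of the tautological model in $\cL(\sP)$ under a test functor. In $\cL(\sP)$ we have $\Hom(w,w')=\Fp[\sP(w,w')]$. Now pass to the limit over $\sP$.
\end{proof}

\section{Natural Endomorphisms and Pure Braids}\label{sec:braids}

The goal of this section is to recover the profinite pure braid group $\Phat_n$ from Hopf algebras. Put $V=V_1\ot\cdots\ot V_n$. Let $\Omega\subseteq\sY(V,V)$ be the closed set of profinite words that are maps of Yetter--Drinfeld modules in every model.

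\begin{theorem}\label{thm:braids}
\begin{enumerate}
\item The braiding induces a bijection $\Phat_n\to\Omega$.
\item The natural operations $V\to V$ that are maps of Yetter--Drinfeld modules form the algebra $k\bb{\Phat_n}$.
\end{enumerate}
\end{theorem}

\subsection{Reduction of the Proof}

We first deduce (2) from (1). Let $\rho\colon LV\to V$ be the action. The two maps
\[
x\mapsto x\circ\rho,\qquad x\mapsto\rho\circ(\id\ot x)
\]
from $\sY(V,V)$ to $\sY(LV,V)$ have a common retraction, namely precomposition with $\eta\ot\id$. Suppose a measure $\alpha$ is $L$-linear. Then its two pushforwards agree, so the two images of its support agree. Applying the retraction shows that the two maps agree at each point of the support. The same argument applies to the coaction, using $\varepsilon$. So the operations in (2) are exactly the measures supported on $\Omega$.

For (1) we use the congruence subgroup property in genus zero \cite{asada}, \cite[Theorem 1.1]{mcreynolds}. It says that the profinite completion of $P_n$ modulo its center embeds in the outer automorphism group of the free profinite group $\Fhat_n$. The closure $\Zhat$ of the center acts faithfully by inner automorphisms when $n\ge2$. So $\Phat_n$ acts faithfully on $\Fhat_n$. Taking finite characteristic quotients of $\Fhat_n$ gives the following statement.
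\begin{quote}
(CSP) For every finite index subgroup $N\subseteq P_n$, there are a finite group $G$ and a point $x\in G^n$ whose stabilizer under the Hurwitz action lies in $N$.
\end{quote}
The Hurwitz action is the braid action for the model $(G;G,\dots,G)$ in finite sets, with the conjugation action and the diagonal coaction. Hence $\Phat_n\to\Omega$ is injective. It remains to prove surjectivity.

\subsection{Invariant Tensors}

The next lemma is the main step. It is an algebraic version of the Alexander trick, suggested by the use of that trick for configuration categories in \cite{bw}.

\begin{lemma}\label{lem:invariant}
Consider a model in a hom-finite additive category $\cC$ that has kernels, preserved by $\ot$ in each variable. Suppose $s\colon Z\to V$ is a map in $\cC$ with $bs=s$ for all $b\in P_n$. Then $\alpha s=s$ for all $\alpha\in\Omega$.
\end{lemma}

\begin{proof}
Work in $\cC^{[n]}$, with $L$ in degree $\varnothing$ and $V_i$ in degree $\{i\}$. This does not change the value of $\alpha$ on $V$.

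For a subset $I$, let $V_I$ be the product of the $V_i$ with $i\in I$, in increasing order. Let $\Gamma_I\subseteq V_I$ be the subobject fixed by all pure braids. If $I=J\sqcup J'$, then all braids $V_I\to V_JV_{J'}$ agree on $\Gamma_I$, and they carry it into $\Gamma_J\Gamma_{J'}$. These maps make $\Gamma=(\Gamma_I)$ a connected coalgebra in $\YD(L)$. It is coassociative and cocommutative because braids with the same permutation agree on $\Gamma_I$.

Let $B$ be the tensor algebra on $\bigoplus_{I\ne\varnothing}\Gamma_I$, with the coproduct extending that of $\Gamma$. It is a connected graded bialgebra in $\YD(L)$, hence a Hopf algebra. Then $K=B\#L$ is an iterated nilpotent extension of $L$, so $K\in\cV$.

Consider $\alpha$ on the model $(K;M,\dots,M)$. It fixes $1\ot\cdots\ot1$, because the units define a morphism from the trivial model. It is also $K$-linear, and $M$ is generated by $1$. Therefore $\alpha\circ\Delta^{(n)}=\Delta^{(n)}$, where $\Delta^{(n)}\colon M\to M^{\ot n}$ is the iterated coproduct.

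The inclusion $\Gamma\to M$ is a coalgebra map and is split monic. By Lemma \ref{lem:singular} it is a morphism over $\iota$. So $\alpha\circ\Delta^{(n)}=\Delta^{(n)}$ also holds for the model $(L;\Gamma,\dots,\Gamma)$. Now project the $i$th factor of $\Gamma^{\ot n}$ to $\Gamma_{\{i\}}=V_i$. We find that $\alpha$ fixes the inclusion $\Gamma_{\{1,\dots,n\}}\to V$, through which $s$ factors.
\end{proof}

\subsection{Hurwitz Orbits}

\begin{lemma}
On each model, an element $\alpha\in\Omega$ agrees with a pure braid.
\end{lemma}

\begin{proof}
Let $\sP$ be the quotient defined by the model. We work with the tautological model in $\cL(\sP^{\mathrm{op}})^{\mathrm{op}}$, to which Lemma \ref{lem:invariant} applies. Choose $G$ and $x$ as in (CSP), for the kernel $N$ of the action of $P_n$ on $V$.

On the model $(L\ot\Fp[G];V_1\boxtimes\Fp[G],\dots,V_n\boxtimes\Fp[G])$, the word $\alpha$ acts as $\alpha_V\ot\alpha_G$. Here $\alpha_G$ is a self-map of the set $G^n$. The map
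\[
s=\sum_{b\in P_n/\mathrm{Stab}(x)}b\ot bx\ \colon\ V\longrightarrow V\ot\Fp[G^n]
\]
is fixed by $P_n$. Hence $\sum\alpha_Vb\ot\alpha_G(bx)=\sum b\ot bx$.

The right side has a non-zero component at every point of the orbit $P_nx$. So $\alpha_G$ permutes this orbit. Write $\alpha_G(x)=b_0x$. Comparing the components at $b_0x$ gives $\alpha_V=b_0$.
\end{proof}

Any two models are dominated by their product, taken in the product category. So the image of $\Phat_n$ is dense in $\Omega$. It is also compact, and this finishes the proof of Theorem \ref{thm:braids}.

\section{Twists of Braided Categories}\label{sec:twists}

In this section we recall $\GT$ and prove two facts about its linear enlargement. Throughout, $\cD$ is a braided category in which $P_n$ acts on each product of $n$ objects through a finite quotient. Every hom-finite braided category has this property.

\subsection{The Grothendieck--Teichm\"uller Group}

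\begin{definition}
\begin{enumerate}
\item A \textbf{linear twist} is a pair $\ell=(a,u)$ of units $a\in k\bb{\Phat_3}$ and $u\in k\bb{\Phat_2}$ with two properties. Deleting any strand sends $a$ and $u$ to $1$. The associator $a$ and the braiding $c\circ u$ satisfy the pentagon and hexagon equations in the completed group algebras.
\item For a $k$-linear $\cD$, we write $\cD^\ell$ for $\cD$ with this associator and braiding.
\item A \textbf{twist} is a linear twist with $a\in\Phat_3$ and $u\in\Phat_2$. It can be applied to any $\cD$.
\item Twists form a monoid, with $\cD^{gh}=(\cD^g)^h$. Its group of invertible elements is $\GT$.
\end{enumerate}
\end{definition}

This is Drinfeld's definition \cite[\S4]{drinfeld}, up to the order of multiplication. In the usual coordinates, $a=f(t_{12},t_{23})$ with $f$ in the closed commutator subgroup of $\Fhat_2$, and $u=t^m$ with $\lambda=2m+1$.

Once a bracketing is chosen, a pure braid $b$ acts in $\cD^g$ as a profinite braid $g(b)$ acts in $\cD$. This defines endomorphisms of the groups $\Phat_n$ that commute with deletion of strands. They are automorphisms when $g\in\GT$. For the bracketing $(XY)Z$ we have
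\begin{equation}\label{eq:gt}
g(t_{12})=t_{12}^\lambda,\qquad g(t_{23})=f^{-1}t_{23}^\lambda f .
\end{equation}

\subsection{Gauge Transformations}

A \textbf{gauge transformation} from $\ell'$ to $\ell$ is a unit $I\in k\bb{\Phat_2}$ of augmentation $1$ which, used as a monoidal constraint, makes the identity functor $\cD^{\ell'}\to\cD^\ell$ braided monoidal for every $\cD$. Any $\ell$ and $I$ determine an $\ell'$.

\begin{lemma}\label{lem:gauge}
Suppose $I$ is a gauge transformation between a twist $g$ and the trivial twist. Then $g=1$, and $I=t^m$ for some $m\in\Zhat$.
\end{lemma}

\begin{proof}
Since $I$ commutes with $c$, we have $u=1$. After possibly inverting $I$, the condition on associators is
\[
a\,I_{12,3}\,I_{1,2}=I_{1,23}\,I_{2,3}.
\]
Pass to the abelianization of $\Phat_3$, where $a=1$, and put $t_{12}=1$. This gives $I(t_{13}t_{23})=I(t_{13})I(t_{23})$. So $I$ is group-like, say $I=t^m$. Both $I_{12,3}I_{1,2}$ and $I_{1,23}I_{2,3}$ are then the $m$th power of the full twist, and $a=1$.
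\end{proof}

\begin{lemma}\label{lem:linear}
Every linear twist is related to a twist by a gauge transformation.
\end{lemma}

\begin{proof}
Let $\ell=(a,u)$. Let $\cD_i=\YD(k[G_i])$ in finite-dimensional vector spaces, for finite groups $G_i$, and let $\cD_{12}=\YD(k[G_1\times G_2])$. By (CSP), identities in the completed group algebras of products of pure braid groups can be checked on exterior products in such categories.

In $\cD_{12}^\ell$, objects of $\cD_1$ have trivial double braiding with objects of $\cD_2$, because $u$ has augmentation $1$. So the middle-four interchange of $\cD_{12}^\ell$ makes
\[
\boxtimes\colon\cD_1^\ell\times\cD_2^\ell\longrightarrow\cD_{12}^\ell,\qquad (X,X')\mapsto(X\boxtimes\one)\ot(\one\boxtimes X')
\]
a braided monoidal functor \cite[\S5]{js}. Its constraint is the action of a universal unit $\kappa\in k\bb{\Phat_2\times\Phat_2}$, with $(\varepsilon\ot\id)\kappa=1$.

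By coherence, the associator is a monoidal transformation between the two iterates of this functor on three factors. It is the identity, since pure braids act trivially on a product of objects from different factors. Likewise the braiding between the two factors is a monoidal transformation, and it is the plain symmetry. Therefore
\[
(\kappa\ot1)\,(\Delta\ot\id)\kappa=(1\ot\kappa)\,(\id\ot\Delta)\kappa,\qquad \kappa_{21}=\kappa .
\]

We claim that $\kappa\,\Delta(I)=I\ot I$ for some unit $I$ of augmentation $1$. Let $G$ be a finite quotient of $\Phat_2=\Zhat$. The coproduct $x\mapsto\kappa\Delta(x)$ makes $k[G]$ a cocommutative coalgebra, on which $G$ acts by translation. The map $x\ot z\mapsto\kappa\Delta(x)(1\ot z)$ is bijective. Dually, the spectrum of the dual algebra is a $G$-torsor over $k$. This torsor is trivial because $k$ is algebraically closed. So the solutions $I$ in $k[G]$ form a basis, permuted transitively by $G$. In particular they are units. An inverse limit of non-empty finite sets is non-empty, which proves the claim.

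Let $\ell'=(a',u')$ be obtained from $\ell$ by the gauge transformation $I^{-1}$. Then $\boxtimes$ is braided monoidal for $\ell'$ with constraint $\kappa\,\Delta(I)(I\ot I)^{-1}=1$. This says that $\Delta a'=a'\ot a'$ and $\Delta u'=u'\ot u'$. So $\ell'$ is a twist.
\end{proof}

\section{Twisted Hopf Algebras and the Segal Condition}\label{sec:segal}

We now define $L^g$ by \v{S}evera's construction. The main result of this section is Theorem \ref{thm:segal}, which says that $L^g$ exists when $L$ is nearly cocommutative.

\subsection{The Segal Condition}

Suppose $Q$ is a cocommutative coalgebra in a braided category $\cD$, and $F\colon\cD\to\cC$ is a braided oplax monoidal functor to a symmetric monoidal category. The \textbf{Segal maps} are
\[
\tau_{X,Y}\colon F((XQ)Y)\xrightarrow{\ \Delta\ }F((X(QQ))Y)\cong F((XQ)(QY))\xrightarrow{\ F_2\ }F(XQ)\,F(QY).
\]
The triple $(\cD,Q,F)$ satisfies the \textbf{Segal condition} if these maps and the map $F(Q)\to\one$ are invertible. In \cite{severa} such a functor is called $Q$-adapted.

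\begin{theorem}[{\cite[Theorem 1]{severa}}]\label{thm:severa}
If the Segal condition holds, then $H=F(QQ)$ is a Hopf algebra. Its coalgebra structure comes from the braided tensor product $Q\ot Q$. Its product is $F(\id\ot\varepsilon\ot\id)\circ\tau_{Q,Q}^{-1}$, its unit is $F(\Delta)$, and its antipode is $F(c)$.
\end{theorem}

\begin{remark}\label{rk:compare}
The construction is functorial in the following sense. Suppose $\Xi\colon\cD\to\cD'$ is a strong braided monoidal functor, with $\Xi Q\cong Q'$ as coalgebras. Suppose $F'\Xi\to F$ is a monoidal transformation that is invertible on objects of the form $QY$. Then $\tau_{X,Y}$ is identified with $\tau'_{\Xi X,\Xi Y}$. So the Segal condition for the second triple implies it for the first, and the two Hopf algebras are isomorphic.
\end{remark}

The first assertion of the next lemma is stated in \cite[Remark 5]{severa}. We include a proof.

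\begin{lemma}\label{lem:omega}
Suppose the Segal condition holds and $\cC$ is a test category. Then $\omega(X)=F(QX)$ is a strong braided monoidal functor $\cD\to\YD(H)$. It satisfies the hypotheses of Remark \ref{rk:compare} for the coalgebra $\eta_!\one$ and the functor $\varepsilon_!$ of $H$.
\end{lemma}

\begin{proof}
The action is $F(\id\ot\varepsilon\ot\id)\circ\tau_{Q,X}^{-1}$. It is associative and unital by the simplicial argument that proves Theorem \ref{thm:severa}, with the last $Q$ replaced by $X$.

For each coalgebra $P$ in $\cD$, the functor $\omega_P=F(P\ot-)$ is oplax monoidal, by doubling $P$ and braiding the second copy past $X$. For $P=Q$, the constraint $\omega_2$ differs from $\tau_{X,Y}$ by braidings, so it is invertible. Coalgebra maps induce monoidal transformations. Since $F$ is braided, $F_2\colon\omega_{PP'}\to F(P)\ot\omega_{P'}$ is also monoidal. Both $\id\ot\Delta$ and $\id\ot\varepsilon$ are coalgebra maps out of $QQ$. Hence the action $H\ot\omega\to\omega$ is monoidal, which says that $\omega_2$ is $H$-linear.

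Let $\beta_{X,Y}=\omega_2\,\omega(c)\,\omega_2^{-1}$, and define $\delta(x)=x_{(-1)}\ot x_{(0)}=\beta_{X,Q}(x\ot1)$. Let $\pi_Y\colon\omega Y\to FY$ be induced by the counit of $Q$. Since $F$ is braided, $\pi_Y$ intertwines $\beta_{X,Y}$ with the symmetry of $\omega X$ and $FY$. We also have
\[
\tau_{Q,Y}=(\id\ot\pi_{QY})\circ\omega_2\circ\omega(\Delta\ot\id).
\]
So $\tau_{Q,Y}$ intertwines $\beta_{X,QY}$ with the map that moves $\omega X$ past $H$ by $\beta_{X,Q}$, and past $\omega Y$ by the symmetry. The action therefore intertwines this last map with $\beta_{X,Y}$. Evaluating at the unit of $H$ gives
\[
\beta_{X,Y}(x\ot y)=x_{(-1)}\cdot y\ot x_{(0)} .
\]
The naturality of $\beta$ for $\Delta$ and $\varepsilon$, together with one hexagon, shows that $\delta$ is a coaction. The $H$-linearity of $\beta_{X,Q}$ is the Yetter--Drinfeld condition. The other hexagon shows that $\omega_2$ is colinear.

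Finally, $\omega Q$ is the regular module $H$ with its own coproduct. It has $\delta(1)=1\ot1$ because $Q$ is cocommutative, so it is $\eta_!\one$. The maps $\pi_Y$ induce a monoidal transformation $\varepsilon_!\omega\to F$. This is invertible on $QY$, since $\tau_{Q,Y}$ identifies $\omega(QY)$ with the free module on $F(QY)$.
\end{proof}

\subsection{Twisting a Hopf Algebra}

Let $L$ be a Hopf algebra in a test category, and let $Q$ and $F$ be as in section \ref{sec:finite}. There is an identification
\[
X\ot Y\cong F(XQY),\qquad x\ot y\mapsto[x\ot1\ot y],
\]
with inverse $[x\ot h\ot y]\mapsto S^{-1}(h_1)\cdot x\ot S(h_2)\cdot y$. Under it, the Segal maps of $(\YD(L),Q,F)$ are identities. The Hopf algebra $F(QQ)$ is identified with $L$ by $h\mapsto[1\ot h]$.

Pure braids fix the iterated coproducts of $Q$. They also act trivially after composition with $F(X_1\cdots X_n)\to F(X_1)\cdots F(X_n)$. So for every twist $g$, the object $Q$ is still a cocommutative coalgebra in $\YD(L)^g$, and $F$ is still braided oplax monoidal. After extending scalars to $k$, the same holds for linear twists, and gauge transformations respect both structures. The twisted Segal map $\tau^g_{X,Y}$ is a profinite word from $XY$ to $XY$.

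\begin{definition}
Call $L$ \textbf{$g$-Segal} if all the maps $\tau^g_{X,Y}$ are invertible. In this case $L^g$ is the Hopf algebra of the triple $(\YD(L)^g,Q,F)$, carried by the object $F(QQ)=L$.
\end{definition}

The structure maps of $L^g$ are profinite words that depend only on $g$. Indeed, the inverse of an invertible element $\tau$ of a finite monoid is $\lim\tau^{\,n!-1}$. The antipode of $L^g$ is $F(c\,t^m)=S^\lambda$. By Lemma \ref{lem:omega} and Remark \ref{rk:compare}, if $L$ is $g$-Segal and $L^g$ is $h$-Segal, then $L$ is $gh$-Segal. Moreover,
\begin{equation}\label{eq:compose}
(L^g)^h\cong L^{gh}
\end{equation}
by an isomorphism that is a profinite word.

\begin{lemma}\label{lem:variety}
The $g$-Segal Hopf algebras form a variety. It is defined by the invertibility of one element $\tau^g\in\widehat{\sH}(4;4)$.
\end{lemma}

\begin{proof}
For a comodule $X$, let $\mathrm{Ind}\,X=L\ot X$ be the free module, with coaction
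\[
h\ot x\mapsto h_1x_{(-1)}S(h_3)\ot h_2\ot x_{(0)}.
\]
It is a Yetter--Drinfeld module. Put $R=\mathrm{Ind}\,L$ and $\tau^g=\tau^g_{R,R}$.

For $X\in\YD(L)$, let $\underline X$ be the same object with the trivial structure. The action and coaction give maps
\[
X\longleftarrow\mathrm{Ind}\,X\longrightarrow R\ot\underline X
\]
in $\YD(L)$. In $\cC$, the first is split epic and the second is split monic. If $\tau^g$ is invertible, then so is the Segal map of $R\underline X$ and $R\underline Y$. By naturality, the Segal map of $\mathrm{Ind}\,X$ and $\mathrm{Ind}\,Y$ is monic, hence invertible. So $\tau^g_{X,Y}$ is epic, hence invertible. Finally, the invertibility of $\tau^g$ is the equation $\lim(\tau^g)^{n!}=\id$.
\end{proof}

\subsection{Nearly Cocommutative Hopf Algebras Satisfy the Segal Condition}

\begin{theorem}\label{thm:segal}
Suppose $g\in\GT$ and $L\in\cN$. Then $L$ is $g$-Segal, and $L^g\in\cN$.
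\end{theorem}

We divide the proof into three lemmas, in which $g\in\GT$ is fixed.

\begin{lemma}
Every cocommutative finite Hopf algebra is $g$-Segal.
\end{lemma}

\begin{proof}
The coalgebra maps $L\ot L\to L$ form a finite group under convolution. So each $w\in\Fhat_2$ defines an operator
\[
T_w(x\ot y)=x_{(0)}\ot w(x_{(-1)},y_{(-1)})\cdot y_{(0)} .
\]
Let $\varphi_w$ be the endomorphism of $\Fhat_2$ that fixes the first generator and conjugates the second by $w$. The Yetter--Drinfeld condition gives $T_{w'}T_w=T_{\varphi_w(w')w}$.

The coaction of $Q$ is trivial, so $t_{Q,Q}=\id$. Hence the associator of $(X,Q,Q)$ is trivial. The associator of $(XQ,Q,Y)$ multiplies the middle factor on the left by $f(x_{(-1)},y_{(-1)})$. Therefore $\tau^g_{X,Y}=T_w$ with $w=f^{-1}$.

Since $g$ is invertible, the two elements in \eqref{eq:gt} generate $\Fhat_2$. So $\varphi_w$ is surjective. If $\varphi_w(w')=w^{-1}$, then $T_{w'}$ is a left inverse of $T_w$.
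\end{proof}

The next argument is a form of Fox calculus, in which an auxiliary strand is moved around $X$.

\begin{lemma}\label{lem:first}
Suppose $L$ is $g$-Segal and $U\in\YD(L)$. Then $K=L[U]$ is $g$-Segal.
\end{lemma}

\begin{proof}
Let $X=(X_0,X_1)$ and $Y=(Y_0,Y_1)$ be objects of $\YD(K)^g$. It suffices to show that $\tau_{X,Y}=\tau^g_{X,Y}$ is epic.

\emph{Step 1.} In degree zero, $\tau_{X,Y}$ is the Segal map of $L$ for $(X_0,Y_0)$. If $X_0=0$, then $\tau_{X,Y}$ is the Segal map of $L$ for $(X_1,Y_0)$, and similarly if $Y_0=0$. All these maps are invertible. The cokernel of $\iota_!X_0\to X$ is concentrated in degree one, and the source and target of $\tau$ preserve cokernels in each variable. So we may assume $X=\iota_!X_0$ and $Y=\iota_!Y_0$. Then the actions $UX_0\to X_1$ and $UY_0\to Y_1$ are isomorphisms.

\emph{Step 2.} Let $A=(\one,U)\subseteq K$, with the adjoint action and the coaction $\Delta$. The unit $\one\to A$ is a map in $\YD(K)$ with cokernel $U\langle1\rangle$. The counit $A\to\one$ is $K$-linear, so it induces maps
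\[
\rho\colon F(AW)\to F(A)F(W)\to F(W).
\]
Using the double braiding and the associators of $\YD(K)^g$, define
\[
d_W=\rho\circ\bigl(F(t_{A,X}\ot\id_W)-\id\bigr)\colon F(AXW)\longrightarrow F(XW).
\]
This map vanishes on $F(\one XW)$, so we regard it as defined on $F(U\langle1\rangle XW)$. The naturality of $\tau$ and the coassociativity of $F_2$ give
\[
\tau_{X,Y}\circ d_{QY}=(d_Q\ot\id)\circ\tau_{U\langle1\rangle X,\,Y}.
\]
The last Segal map is invertible by Step 1. Hence every map $\psi$ with $\psi\circ\tau_{X,Y}=0$ satisfies $\psi\circ(d_Q\ot\id)=0$.

\emph{Step 3.} We show that $d_Q$ is epic in degree one. Suppose $\phi\circ d_Q=0$. Let $\Pi\subseteq\Phat_3$ be the kernel of deletion of the first strand, acting on $A(XQ)$ through the untwisted braiding. It is generated by $t_{12}$ and $t_{1,23}$. Since $g$ is invertible, it is also generated by $g(t_{12})$ and $g(t_{1,23})=t_{1,23}^\lambda$.

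The stabilizer of $\phi\rho$ in $\Pi$ contains $g(t_{12})$ by assumption. It contains $t_{1,23}$ because $F$ is braided. So it contains $t_{12}$. In the untwisted category we have $(\varepsilon\ot\id)\,t(a\ot x)=a\cdot x$. Thus $\rho\circ(F(t_{12})-\id)$ sends $[u\ot x\ot1]$ to $[u\cdot x\ot1]$. By Step 1, $\phi$ vanishes in degree one.

\emph{Step 4.} By Steps 2 and 3, $\psi$ vanishes on $F(XQ)_1\ot F(QY)_0$. Now repeat these steps with $A$ placed to the right of $Y$. The map $(\id\ot\varepsilon)\,t_{Y,A}$ is the braiding followed by the action. So $\psi$ also vanishes on $F(XQ)_0\ot F(QY)_1$, and $\psi=0$.
\end{proof}

\begin{lemma}
Every nilpotent extension of a $g$-Segal Hopf algebra is $g$-Segal.
\end{lemma}

\begin{proof}
We check that the word $\tau^g$ of Lemma \ref{lem:variety} is invertible. Enlarge $\cC$ to a test category, and write the extension as $K=B\#L$. Let $U$ be the part of $B$ of positive degree.

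Let $T'$ be the tensor algebra on $U$, with the coproduct extending that of $B$. The Hopf map $T'\#L\to K$ is split epic in $\cC^{\le N}$, so it suffices to treat $T'\#L$. The structure maps of $T'\#L$ do not decrease tensor length. Their length-preserving components are the structure maps of $T(U)\#L$, with $U$ primitive. So by triangularity it suffices to treat $T(U)\#L$.

Fix a length $d$. In $(\cC^{\le N})^{[d]}$, form $T(U_1\oplus\cdots\oplus U_d)\#L$, where $U_i$ is a copy of $U$ in degree $\{i\}$. This is $g$-Segal, by $d$ applications of Lemma \ref{lem:first}. Identifying the copies of $U$ maps the multilinear part of its fourth tensor power to the length $d$ part of $(T(U)\#L)^{\ot4}$. This map is split epic and commutes with all words. So $\tau^g$ is epic, hence invertible, in length $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:segal}]
By the lemmas, the $g$-Segal Hopf algebras form an admissible variety. Those with $L^g\in\cN$ form a subvariety, because the structure maps of $L^g$ are profinite words. This subvariety is closed under nilpotent extensions, since $(K^g)_0=(K_0)^g$. If $L$ is cocommutative, then pure braids act trivially on the tensor powers of $Q$, so $L^g=L$. Thus the subvariety is admissible, and it contains $\cN$.
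\end{proof}

\begin{example}
Let $K$ be as in Example \ref{ex:graded}, and let $\sigma\in\GQ$. Twisting all the truncations gives a graded Hopf algebra $K^\sigma$ on the same graded vector space. Its antipode is $S^{\chi(\sigma)}$, where $\chi$ is the cyclotomic character. The construction commutes with Hopf maps and tensor products.
\end{example}

\section{Characterization of Automorphisms}\label{sec:auto}

In this section we prove Theorem \ref{thmB}. All models are taken in $\Fp$-linear test categories. The word \emph{natural} means compatible with test functors and with morphisms of models.

Say that a twist $g$ \textbf{preserves} $\cV$ if every $L\in\cV$ is $g$-Segal and $L^g\in\cV$. Then $L\mapsto L^g$ defines a continuous endomorphism $\Phi_g$ of $\sH_\cV$. By \eqref{eq:compose}, these twists form a submonoid, and $\Phi_g\Phi_h$ is conjugate to $\Phi_{gh}$. The group of units of this submonoid is $\GT_\cV$. So there is a homomorphism $\GT_\cV\to\Out(\sH_\cV)$.

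\subsection{Twisting Is Faithful}

\begin{proposition}\label{prop:faithful}
Suppose the twist $g$ preserves $\cV$ and $\Phi_g$ is inner. Then $g=1$.
\end{proposition}

\begin{proof}
By hypothesis, a profinite word gives isomorphisms $L^g\cong L$. Composing with $\omega$ gives braided monoidal functors $\Psi\colon\YD(L)^g\to\YD(L)$. They do not change underlying objects. Their actions, coactions, and constraints are profinite words. In particular $\Psi$ preserves morphisms over Hopf maps.

Take $V\in\YD(L)$, and put $K=L[V]$ and $M=\iota_!\one=(\one,V)$. The unit $\one=\Psi\one\to\Psi M$ is a morphism over $\iota$, so it extends to a map $\nu\colon M\to\Psi M$ in $\YD(K)$. By Lemma \ref{lem:omega}, the module $\Psi Q$ over $K$ is generated by its unit. Hence so is its quotient $\Psi M$, and $\nu$ is an isomorphism.

By Lemma \ref{lem:singular}, the inclusion $V\langle1\rangle\to M$ is a morphism over $\iota$. So the degree one part of $\Psi M$ is $\Psi V$. Therefore $\nu$ gives a natural isomorphism $V\cong\Psi V$.

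Transporting the constraint of $\Psi$ makes the identity functor $\YD(L)^g\to\YD(L)$ naturally braided monoidal. By Theorem \ref{thm:braids}, the constraint is a scalar multiple of a gauge transformation. Lemma \ref{lem:gauge} now gives $g=1$.
\end{proof}

\subsection{Automorphisms Preserve Tensor Products}

Let $\Phi$ be any automorphism of $\sH_\cV$. It acts on first order extensions. So it induces a natural autoequivalence of the category of pairs, defined by
\[
(\Phi L)[\Phi V]\cong\Phi(L[V]).
\]
The following properties are immediate.
\begin{enumerate}
\item[(a)] $\Phi$ commutes with the functors $f_!$, since these are defined by a universal property.
\item[(b)] $\Phi$ is the identity on $\YD(\one)=\cC$, since $(\one,V)$ has only one Hopf structure extending that of $\one$.
\item[(c)] $\Phi(V\boxtimes\one)=\Phi V\boxtimes\one$, since $(L\ot L')[V\boxtimes\one]=L[V]\ot L'$. The same holds in the other variable. In particular $\Phi\one=\one$.
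\item[(d)] The object $\Phi V$ is a natural retract of $V\ot L$.
\end{enumerate}
It is not clear from the definition that $\Phi$ respects the tensor product of $\YD(L)$. We begin with the quotient
\[
(VW)_t=\mathrm{coker}(\id-t\colon VW\to VW).
\]

\begin{lemma}\label{lem:coinv}
There are natural isomorphisms
\[
\Phi((VW)_t)\cong(\Phi V\,\Phi W)_t\qquad\text{and}\qquad \Phi(V\boxtimes V')\cong\Phi V\boxtimes\Phi V'.
\]
\end{lemma}

\begin{proof}
Consider the category of Hopf algebras in $\cC^{[2]}$ whose two first order restrictions are identified with $L[V]$ and $L[W]$. Put $X=VW\oplus WV$. By Radford's theorem, an object amounts to a module $Z\in\YD(L)$ in degree $\{1,2\}$, with a product $X\to Z$ and a reduced coproduct $Z\to X$ whose composite is $\id+c$. There is a terminal object $K$, which has $Z=X$ and product $\id+c$.

Let $Y\in\YD(L)$ be placed in degree $\{1,2\}$. Hopf maps $K\to L[Y]$ extending $\id_L$ correspond to maps $\mathrm{coker}(\id+c)\to Y$. This cokernel is $(VW)_t$. So $(VW)_t$ is determined by universal properties in categories of Hopf algebras. These are preserved by $\Phi$, which gives the first isomorphism.

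The modules $V\boxtimes\one$ and $\one\boxtimes V'$ have trivial double braiding. So the second isomorphism follows from the first and (c).
\end{proof}

\begin{lemma}\label{lem:J}
There is a natural isomorphism $J\colon\Phi V\ot\Phi W\to\Phi(V\ot W)$ in $\YD(\Phi L)$. It is the identity if any of $L$, $V$, or $W$ is $\one$.
\end{lemma}

\begin{proof}
We first recover $VW$ from quotients of the form $(-)_t$. Let $G_N$ be cyclic of order $N$, with generator $z$. Let $X_N$ and $Y_N$ be the regular representation of $G_N$ over $\Fp$, placed in degree $1$ and in degree $z$ respectively. They are Yetter--Drinfeld modules over $\Fp[G_N]$. The double braiding on $X_NY_N$ is $z\ot\id$. So $F(X_NY_N)$ is free of rank one over $\Fp[t]/(t^N-1)$.

Choose $N$ such that $t^N=\id$ on $VW$. Let $\pi\colon L\ot\Fp[G_N]\to L$ be the projection. Then $v\ot w\mapsto v\ot w\ot[1\ot1]$ is an isomorphism
\[
VW\ \cong\ \pi_!\bigl((V\boxtimes X_N)(W\boxtimes Y_N)\bigr)_t .
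\]
Apply $\Phi$, and use (a) and Lemma \ref{lem:coinv}. This gives an epimorphism
\[
\Phi V\ot\Phi W\ot E_N\longrightarrow\Phi(VW),\qquad E_N=F(\Phi X_N\ot\Phi Y_N),
\]
where $E_N$ is a finite vector space.

These maps are compatible with the reductions $G_{N'}\to G_N$ for $N\mid N'$. By (d), the maps $E_{N'}\to E_N$ are surjective. So the elements of $\lim E_N$ define natural maps $\Phi V\ot\Phi W\to\Phi(VW)$, which are jointly epic in every model.

Put $V*W=\Phi^{-1}(\Phi V\ot\Phi W)$. We have found a jointly epic family of natural maps $j\colon V*W\to VW$. The same argument for $\Phi^{-1}$ gives a jointly epic family of natural maps $j'\colon VW\to V*W$. By Theorem \ref{thm:braids}, the composites $jj'$ lie in $\Lambda=\Fp\bb{\Phat_2}$.

The profinite commutative ring $\Lambda$ is a product of local rings $e_{\mathfrak m}\Lambda$, indexed by its open maximal ideals. The composites $jj'$ are jointly epic on $X_NY_N$, which is free over $\Lambda/(t^N-1)$. So for each $\mathfrak m$, some composite $j_{\mathfrak m}j'_{\mathfrak m}$ lies outside $\mathfrak m$. Define
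\[
j=\sum_{\mathfrak m}e_{\mathfrak m}j_{\mathfrak m},\qquad j'=\sum_{\mathfrak m}j'_{\mathfrak m}e_{\mathfrak m}.
\]
These sums are finite in each model, and $jj'$ is a unit of $\Lambda$. Thus $j$ is split epic. The same statement for $\Phi^{-1}$ gives a split epimorphism $VW\to V*W$. By hom-finiteness, $j$ is an isomorphism. Put $J=\Phi(j)$.

For $L=\one$, the map $J$ is a natural endomorphism of the product of two arbitrary objects, so it is a scalar. Rescale $J$ to make this scalar $1$. By Theorem \ref{thm:braids} with $n=1$, the maps $J_{V,\one}$ and $J_{\one,W}$ are scalars. They equal $1$, as one sees by taking $L=\one$.
\end{proof}

\subsection{Every Automorphism Is a Twist}

\begin{proposition}\label{prop:onto}
Every automorphism $\Phi$ of $\sH_\cV$ is conjugate to $\Phi_g$ for some twist $g$ that preserves $\cV$.
\end{proposition}

\begin{proof}
Transport the associator and the braiding of $\YD(\Phi L)$ to $\YD(L)$ along $(\Phi,J)$. By Theorem \ref{thm:braids}, the result is given by a linear twist $\ell$ that does not depend on $L$. So $(\Phi,J)$ is a braided monoidal equivalence $\YD(L)^\ell\to\YD(\Phi L)$.

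By (a) and (b), this equivalence carries $Q=\eta_!\one$ and $F=\varepsilon_!$ to their counterparts for $\Phi L$. Let $e\colon\one\to Q$ and $r_X\colon X\to FX$ be the universal morphisms over $\eta$ and $\varepsilon$. The coproduct of $Q$ and the constraint of $F$ are characterized by
\[
\Delta\circ e=e\ot e,\qquad F_2\circ r_{XY}=r_X\ot r_Y .
\]
The isomorphism $J$ is natural for morphisms over $\eta$ and $\varepsilon$, and it is the identity over the trivial Hopf algebra. So both structures are preserved. The counits are preserved by (c).

By Lemma \ref{lem:linear}, there is a gauge transformation from a twist $g$ to $\ell$. Extend scalars to $k$, and apply Remark \ref{rk:compare} to the composite
\[
\YD(L)^g\longrightarrow\YD(L)^\ell\longrightarrow\YD(\Phi L).
\]
The maps $\tau^g_{X,Y}$ become invertible over $k$, so they are already invertible. We also obtain a natural Hopf isomorphism $\theta\colon L^g\to\Phi L$ with coefficients in $k$. By Lemma \ref{lem:measures}, $\theta$ is a measure on $\sH_\cV(1;1)$.

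It remains to see that $\theta$ is a single word. Let $\mu^g$ and $\mu^\Phi$ be the products of $L^g$ and $\Phi L$. Then
\[
\theta\circ\mu^g=\mu^\Phi\circ(\theta\ot\theta)
\]
as measures on $\sH_\cV(2;1)$. Push this equation forward along the map
\[
\sH_\cV(2;1)\to\sH_\cV(1;1)^2,\qquad y\mapsto\bigl(y\circ(\id\ot\eta),\ y\circ(\eta\ot\id)\bigr).
\]
Since $\eta$ is the only word with no inputs and one output, it is the unit for both products and is fixed by every word. So the left side becomes the diagonal image of $\theta$, and the right side becomes $\theta\ot\theta$. A non-zero measure with this property is a point. This point is invertible on every $L\in\cV$, so it is an invertible element of $\sH_\cV(1;1)$.
\end{proof}

Apply Proposition \ref{prop:onto} to both $\Phi$ and $\Phi^{-1}$, obtaining twists $g$ and $h$. Then $\Phi_{gh}$ and $\Phi_{hg}$ are inner, so $gh=hg=1$ by Proposition \ref{prop:faithful}. Thus $g\in\GT_\cV$, and $\GT_\cV\to\Out(\sH_\cV)$ is bijective.

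\subsection{The Center}

\begin{proposition}
The map $m\mapsto S^{2m}$ is an isomorphism from $\Zhat$ to the center of $\sH_\cV$.
\end{proposition}

\begin{proof}
The word $S^2$ is a Hopf automorphism, so it is central. On the primitive generators of $\Fp[G_N][Y_N]$ it acts as $z^{-1}$, which has order $N$. So the map is injective.

Suppose $\theta$ is central. Its action on $L[V]$ gives a natural isomorphism $\theta_V\colon V\to V$ over $\theta\colon L\to L$. For $L=\one$, the map $\theta_V$ is a non-zero scalar $s$. Take $K=\one[V]$ and $M=\iota_!\one$. Naturality for $\one\to M$ gives $\theta_M(v\cdot1)=s^2\,v\cdot1$. Naturality for $V\langle1\rangle\to M$ gives $\theta_M(v\cdot1)=s\,v\cdot1$. Hence $s=1$. It follows that $\theta_Q$ fixes the unit, so $\theta_Q=\theta$ for every $L$.

The natural automorphism $I=\theta_{VW}^{-1}\circ(\theta_V\ot\theta_W)$ lies in $k\bb{\Phat_2}$ by Theorem \ref{thm:braids}. It has augmentation $1$ and satisfies $I_{12,3}I_{1,2}=I_{1,23}I_{2,3}$. So $I=t^m$ by Lemma \ref{lem:gauge}.

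Consider the morphism $r\colon QQ\to F(QQ)=L$ over $\varepsilon$, given by $r(h\ot h')=S(h)h'$. By naturality, $r\circ\theta_{QQ}=r$. We also have $r\circ c=S\circ r$. Therefore
\[
\theta\circ r=r\circ(\theta\ot\theta)=r\circ t^m=S^{2m}\circ r .
\]
Since $r$ is split epic, $\theta=S^{2m}$.
\end{proof}

This completes the proof of Theorem \ref{thmB}. By Theorem \ref{thm:segal} we have $\GT_\cN=\GT$, and Theorem \ref{thmA} follows.

\section{Further Questions}\label{sec:next}

We close with two problems that remain open here.

\subsection*{The Full Profinite Completion}

By Theorem \ref{thmB}, the group $\Out(\widehat{\sH})$ is a subgroup of $\GT$. By Lemma \ref{lem:variety}, it consists of the elements $g$ for which $\tau^g$ and $\tau^{g^{-1}}$ are invertible in the monoid $\widehat{\sH}(4;4)$. Our proof of invertibility is an induction that starts from cocommutative Hopf algebras, and it does not reach arbitrary hom-finite categories. Is $\tau^g$ always invertible?

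\subsection*{The Wheeled Properad}

Dualizable Hopf algebras are governed by the wheeled properad generated by $\sH$. Twisting does not change the underlying object, so it preserves dualizability. The proof of Lemma \ref{lem:invariant}, however, uses that words commute with non-invertible Hopf maps, and this fails for words with wheels. So our classification does not apply, and the wheeled properad may have further automorphisms.

\begin{thebibliography}{99}
\small

\bibitem{asada} M. Asada, \emph{The faithfulness of the monodromy representations associated with certain families of algebraic curves}, J. Pure Appl. Algebra 159 (2001).

\bibitem{bs} S. Barkan and J. Steinebrunner, \emph{The equifibered approach to $\infty$-properads}, arXiv:2211.02576.

\bibitem{br} L. Basualdo Bonatto and M. Robertson, \emph{Galois actions on surfaces and a higher genus Grothendieck--Teichm\"uller group}, arXiv:2606.01466.

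\bibitem{bespalov} Yu. Bespalov, \emph{Crossed modules and quantum groups in braided categories}, Appl. Categ. Structures 5 (1997).

\bibitem{bhr} P. Boavida de Brito, G. Horel, and M. Robertson, \emph{Operads of genus zero curves and the Grothendieck--Teichm\"uller group}, Geom. Topol. 23 (2019).

\bibitem{bw} P. Boavida de Brito and M. Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topol. 11 (2018).

\bibitem{ch} H. Chu and P. Hackney, \emph{On rectification and enrichment of infinity properads}, J. London Math. Soc. 105 (2022).

\bibitem{drinfeld} V. G. Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and a group closely connected with $\GQ$}, Leningrad Math. J. 2 (1991), 829--860.

\bibitem{ek} P. Etingof and D. Kazhdan, \emph{Quantization of Lie bialgebras I, II}, Selecta Math. 2 (1996) and 4 (1998).

\bibitem{fresse} B. Fresse, \emph{Homotopy of Operads and Grothendieck--Teichm\"uller Groups}, Math. Surveys Monogr. 217, Amer. Math. Soc., 2017.

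\bibitem{furusho} H. Furusho, \emph{Galois action on knots I: Action of the absolute Galois group}, arXiv:1211.5469.

\bibitem{hry} P. Hackney, M. Robertson, and D. Yau, \emph{Infinity Properads and Infinity Wheeled Properads}, Lecture Notes in Math. 2147, Springer, 2015.

\bibitem{horel} G. Horel, \emph{Profinite completion of operads and the Grothendieck--Teichm\"uller group}, Adv. Math. 321 (2017).

\bibitem{ihara} Y. Ihara, \emph{On the embedding of $\GQ$ into $\GT$}, in: The Grothendieck Theory of Dessins d'Enfants, London Math. Soc. Lecture Note Ser. 200, 1994.

\bibitem{js} A. Joyal and R. Street, \emph{Braided tensor categories}, Adv. Math. 102 (1993).

\bibitem{lns} P. Lochak, H. Nakamura, and L. Schneps, \emph{The Grothendieck--Teichm\"uller group $\GT$ acts on the genus $g$ mapping class group with $0$ or $1$ marked point}, arXiv:2602.12462.

\bibitem{maclane} S. Mac Lane, \emph{Categorical algebra}, Bull. Amer. Math. Soc. 71 (1965).

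\bibitem{mcreynolds} D. B. McReynolds, \emph{The congruence subgroup problem for pure braid groups: Thurston's proof}, New York J. Math. 18 (2012), 925--942.

\bibitem{mv} S. Merkulov and B. Vallette, \emph{Deformation theory of representations of prop(erad)s I, II}, J. Reine Angew. Math. 634 and 636 (2009).

\bibitem{mw} S. Merkulov and T. Willwacher, \emph{Deformation theory of Lie bialgebra properads}, arXiv:1512.05252.

\bibitem{ps} J. Pulmann and P. \v{S}evera, \emph{Quantization of Poisson Hopf algebras}, arXiv:1906.10616.

\bibitem{radford} D. E. Radford, \emph{The structure of Hopf algebras with a projection}, J. Algebra 92 (1985).

\bibitem{rs} M. Robertson and C. Singh, \emph{Grothendieck--Teichm\"uller symmetries of cyclic operads and tangles}, arXiv:2511.05911.

\bibitem{severa} P. \v{S}evera, \emph{Quantization of Lie bialgebras revisited}, arXiv:1401.6164.

\bibitem{vallette} B. Vallette, \emph{A Koszul duality for props}, Trans. Amer. Math. Soc. 359 (2007).

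\end{thebibliography}

\end{document}
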